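\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amscd}
\usepackage[T1]{fontenc}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\fin}{\hfill$\square$\medskip}
\newcommand{\pf}[1]{\medskip\noindent\underline{#1}:\ }
\newcommand{\point}{\medskip\noindent$\bullet$\ }

\begin{document}
\title{Flat invariant manifolds and Kummer rigidity for polarized automorphisms of compact K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and results}

Let $f$ be a holomorphic automorphism of a compact connected K\"ahler manifold $X$ of dimension $k$. We say that the system $(X,f)$ is \emph{hyperbolically polarized} if there are nonzero nef classes $\eta_1,\dots,\eta_r\in H^{1,1}(X,\R)$ such that
$$f^*\eta_i=\delta_i\eta_i,\qquad \delta_1>\dots>\delta_r,\qquad \delta_i\neq1,\qquad (\eta_1+\dots+\eta_r)^k>0 .$$
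This is the invertible counterpart of the relation $f^*\mathcal O(1)=\mathcal O(d)$ on $\mathbf P^k$. Each $\eta_i$ contains a Green current $T_i$, which is closed and positive, has continuous potentials and satisfies $f^*T_i=\delta_iT_i$. We put $T=\sum T_i$. The \emph{Green measure} $\mu$ is the probability measure proportional to $T^k$, and it is invariant. When the action of $f$ on cohomology is simple, $\mu$ is the unique measure of maximal entropy, studied by Dinh, Sibony and De Th\'elin \cite{DS2}, \cite{DTD}.

Automorphisms of positive entropy of K\"ahler surfaces and of hyperk\"ahler manifolds are hyperbolically polarized. More generally, so is $f$ whenever the ratios $d_l/d_{l-1}$ of its dynamical degrees take exactly two values and $f^*$ is diagonalizable on $H^{1,1}$ (see the appendix). The property passes to products and lifts through equivariant generically finite morphisms. It also holds for hyperbolic diagonalizable automorphisms of tori.

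\medskip
A basic question is to find the systems for which $\mu$ has full dimension, or is absolutely continuous. For rational maps of $\mathbf P^1$ they are the Latt\`es examples, by the work of Ledrappier, Zdunik and Mayer \cite{L1}, \cite{Z}, \cite{M}. Berteloot and Dupont \cite{BD} extended the characterization to $\mathbf P^k$, using a theorem of Berteloot and Loeb \cite{BL}.

For automorphisms the expected answer is the following. The system $(X,f)$ is a \emph{Kummer example} if there are a complex torus $A$, a finite group $G$ of automorphisms of $A$, and a bimeromorphic morphism $X\to A/G$ conjugating $f$ to the map induced by an affine automorphism of $A$ which normalizes $G$. Cantat and Dupont \cite{CD} proved that, on projective surfaces, absolute continuity characterizes these examples. This answered a question of Cantat and a conjecture of McMullen. Filip and Tosatti \cite{FT} treated all K3 surfaces, and Jang \cite{Ja} treated projective hyperk\"ahler manifolds whose volume has maximal entropy.

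The proof in \cite{CD} uses that the invariant manifolds are curves, together with the classification of foliated surfaces. Those in \cite{FT} and \cite{Ja} use Ricci-flat metrics. In all three there is one rate of expansion and one rate of contraction. Our main result has no restriction on the dimension or on the number of rates, and assumes neither projectivity nor anything about the canonical bundle.

\begin{theo}\label{TH}
Let $(X,f)$ be hyperbolically polarized. Its Green measure is not singular with respect to Lebesgue measure if and only if $(X,f)$ is a Kummer example. In that case there is a commutative diagram
$$\begin{CD}
\C^k @>F>> \C^k\\
@V{\Phi}VV @VV{\Phi}V\\
X @>f>> X
\end{CD}$$
in which $F$ is affine with linear part $\bigoplus_i\sqrt{\delta_i}\,U_i$, the $U_i$ being unitary, and $\Phi$ is a dominant meromorphic map whose generic fibres are the orbits of a complex crystallographic group.
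\end{theo}

Recall that the action on cohomology is \emph{simple} if $f^*$ has only one eigenvalue of maximal modulus on $H^*(X,\C)$, and this eigenvalue is simple.

\begin{cor}\label{COR}
Let $(X,f)$ be hyperbolically polarized, with simple action on cohomology. Let $\chi_1,\dots,\chi_k$ be the Lyapunov exponents of its measure of maximal entropy. The following are equivalent:
\begin{itemize}
\item[1)] this measure is not singular;
\item[2)] its Hausdorff dimension is $2k$;
\item[3)] $\sum_{\chi_j>0}\chi_j=-\sum_{\chi_j<0}\chi_j=\frac12h_{top}(f)$;
\item[4)] $(X,f)$ is a Kummer example.
\end{itemize}
\end{cor}

As in \cite{BD}, the main task is to transfer regularity from the measure to the currents. We do this first along the invariant manifolds. The polarization determines positive integers $m_i$ with $\sum m_i=k$ (Lemma \ref{mult}). Let $s$ be the number of $\delta_i$ larger than $1$, let $p=m_1+\dots+m_s$ and $q=k-p$, and write
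$$\C^k=\C^{m_1}\oplus\dots\oplus\C^{m_r}=\C^p\times\C^q,\qquad \omega_i=dd^c|Z_i|^2,\qquad D=\bigoplus_i\sqrt{\delta_i}\,\mathrm{Id}_{\C^{m_i}},$$
where $Z_i$ is the variable of $\C^{m_i}$. A holomorphic map $\varphi$ from an open subset of $\C^p$, $\C^q$ or $\C^k$ to $X$ is \emph{flat} if, for every $i$, the current $\varphi^*T_i$ is the restriction of $\omega_i$. If $\varphi$ is flat, so are $f^n\circ\varphi\circ D^{-n}$, $n\in\mathbf Z$. Section 3 is devoted to the following linearization theorem.

\begin{theo}\label{THL}
If $\mu$ is not singular, it has an absolutely continuous hyperbolic ergodic component $\nu$ with the following property. For $\nu$-almost every $x$, the unstable and stable manifolds of $x$ are the images of flat maps $\C^p\to X$ and $\C^q\to X$ sending $0$ to $x$.
\end{theo}

Such a statement is proved in \cite{CD} for surfaces. With several rates, the normal forms along the leaves are polynomial, and renormalization controls only the diagonal blocks of the currents. The remaining coefficients are determined by positivity, through Liouville's theorem.

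In Section 4 we use the bigness of $\sum\eta_i$ to bound flat maps independently of the Pesin constants. This step is modelled on the normality argument of \cite{CD}. In codimension larger than one, limits of disjoint leaves may meet, so the bound does not produce laminations. A version of Journ\'e's lemma \cite{Jo} which allows leaves to cross nevertheless gives the following.

\begin{theo}\label{THR}
If $\mu$ is not singular, there is a nonempty open set on which the $T_i$ are forms of class $\mathcal C^2$ and $T$ is positive definite.
\end{theo}

The map $\Phi$ is then obtained by analytic continuation of a flat chart, and the crystallographic group as in \cite{BL}.

The polarization is used throughout, and we do not prove Kummer rigidity for arbitrary cohomologically hyperbolic automorphisms. For these, in the projective case, Xie \cite{X} produces a big class in the sum of the generalized eigenspaces attached to the ratios $d_l/d_{l-1}$. We do not know whether its components can be chosen nef.

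\section{Preliminaries}

We fix a hyperbolically polarized system, a K\"ahler form $\omega$, and the convention $dd^c=i\partial\bar\partial$.

\point Closed positive $(1,1)$-currents with continuous potentials are multiplied and pulled back by means of their potentials \cite{BT}. These operations are continuous under locally uniform convergence of potentials, and the products give no mass to proper analytic sets. If $S^j=0$, the same relation holds for the restriction of $S$ to any local submanifold. Indeed, in a chart it holds on almost all parallel slices, hence on all of them by continuity.

\point We recall the construction of the Green currents (see \cite{C}, \cite{DS1}). Suppose $\delta_i>1$; otherwise use $f^{-1}$. If $\theta\in\eta_i$ is smooth, then $\delta_i^{-1}f^*\theta=\theta+dd^cv$ with $v$ smooth, and
$$T_i:=\lim_n\delta_i^{-n}f^{n*}\theta=\theta+dd^c\sum_{n\ge0}\delta_i^{-n}v\circ f^n$$
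has continuous potentials. Since $\eta_i$ is nef, it contains a positive current $S=\theta+dd^cu$ with $u\le0$. For small $c>0$ the function $e^{-cu}$ is integrable, so the integrals of $e^{-cu\circ f^n}$ grow at most exponentially. Jensen's inequality gives $\|u\circ f^n\|_{L^1}=O(n)$. Thus $T_i=\lim\delta_i^{-n}f^{n*}S$ is positive.

\point The class $\beta=\sum\eta_i$ is nef and $\beta^k>0$. By Demailly and P\u aun \cite{DP}, it contains a K\"ahler current with analytic singularities. So there are $\epsilon_0>0$, a proper analytic set $\Sigma$, and an upper semicontinuous function $\psi\le0$, finite and continuous outside $\Sigma$, such that
\begin{equation}\label{kahler}
T+dd^c\psi\ge\epsilon_0\,\omega .
\end{equation}
In particular, in a product of $k$ nef classes, replacing a factor $\beta$ by $\epsilon_0[\omega]$ does not increase the product.

\begin{lem}\label{mult}
Exactly one monomial $\eta_1^{m_1}\cdots\eta_r^{m_r}$ of degree $k$ is nonzero. One has $m_i\ge1$, $\prod\delta_i^{m_i}=1$ and $T_i^{m_i+1}=0$.
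\end{lem}

\pf{Proof} Let $M$ be the set of exponents $a$ of degree $k$ with $\eta^a>0$. It is nonempty, and each $a\in M$ satisfies $\prod\delta_i^{a_i}=1$ because $f$ has degree one.

The polynomial $(\sum t_i\eta_i)^k$ is Lorentzian in the sense of Br\"and\'en and Huh \cite{BH}. Indeed, for K\"ahler classes this is the mixed Hodge index theorem \cite{DN}, and Lorentzian polynomials form a closed set. The support of a Lorentzian polynomial has the exchange property: if $M$ contains $a$ and another element, it contains $a-e_i+e_j$ for some $i\ne j$. This would give $\delta_i=\delta_j$. Hence $M$ is a single point $m$.

It follows that $\eta_i^{m_i+1}\beta^{k-m_i-1}=0$, so $\eta_i^{m_i+1}[\omega]^{k-m_i-1}=0$. The positive current $T_i^{m_i+1}$ therefore vanishes. Since $\eta_i\neq0$, we have $m_i\geq1$. \fin

Consequently $\mu$ is proportional to $\bigwedge T_i^{m_i}$, it is invariant, and $p,q\ge1$.

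\point Let $S$ be a closed positive $(1,1)$-current with continuous potentials. Its absolutely continuous part $S_a$ is a semipositive form with integrable coefficients. We need two facts:
\begin{equation}\label{ac}
S^j=0\ \Longrightarrow\ (S_a)^j=0,\qquad\qquad (S^k)_a\le (S_a)^k .
\end{equation}
The first follows from Fatou's lemma applied to local regularizations of $S$. For the second, write $(S^k)_a=h\,dV$ in a chart, and let $H$ be a constant positive form with $H^k=dV$. The mixed Monge--Amp\`ere inequality \cite{Ko}, \cite{Di} states that $S^k\ge h\,dV$ implies $S\wedge H^{k-1}\ge h^{1/k}dV$. Take absolutely continuous parts, and then the infimum over a countable dense set of forms $H$. This gives $(S_a)^k\ge h\,dV$.

\point We use the following results of Pesin theory. An absolutely continuous invariant probability measure with no zero exponent has at most countably many ergodic components, each absolutely continuous \cite{BP}, \cite{L2}. For such a component we have the next lemma, and its analogue for $f^{-1}$.

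\begin{lem}\label{pesin}
Let $\nu$ be ergodic, absolutely continuous and hyperbolic. Let $E^u=E_1\oplus\dots\oplus E_s$ be the Oseledets splitting of the unstable space, ordered by decreasing exponents. The following hold for almost every $x$.
\begin{itemize}
\item[1.] The conditional measures of $\nu$ on unstable manifolds are equivalent to Lebesgue measure, and $W^u(x)\subset\mathrm{Supp}\,\nu$.
\item[2.] There is a measurable partition $\mathcal P$ whose atom $\mathcal P(x)$ is a bounded neighbourhood of $x$ in $W^u(x)$. The atoms $\mathcal P_n(x)=f^{-n}\mathcal P(f^nx)$ decrease with $n$ and their diameters tend to $0$ as $n\to+\infty$. Every compact subset of $W^u(x)$ lies in $\mathcal P_{-n}(x)$ for large $n$.
\item[3.] There are injective holomorphic immersions $\xi_x:E^u_x\to X$ with image $W^u(x)$, measurable in $x$, with $\xi_x(0)=x$ and tangent to the inclusion. The maps $P_x=\xi_{f(x)}^{-1}\circ f\circ\xi_x$ and, for almost every $y\in W^u(x)$, the maps $\xi_y^{-1}\circ\xi_x$ are triangular: their $j$-th component has the form
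$$A_jz_j+(\text{a polynomial in }z_{j+1},\dots,z_s)$$
with $A_j$ linear. For $P_x$, one has $A_j=d_xf|_{E_j}$.
\end{itemize}
\end{lem}

See \cite{LS} and \cite{LY} for the first two assertions. The holomorphic normal forms are constructed in \cite{BDM}. Their behaviour under a change of base point is established in \cite{KS}.

\section{A linearization procedure along the leaves}

In this section $\mu$ is not singular. We first show that $f$ is conformal on each Oseledets space for a suitable measurable metric.

\begin{prop}\label{conf}
The measure $\mu$ has an absolutely continuous ergodic component $\nu$ for which $g:=T_a$ is positive definite almost everywhere. There is an invariant $g$-orthogonal splitting $TX=E_1\oplus\dots\oplus E_r$ with $\dim E_i=m_i$, and $df$ is a $g$-similarity of ratio $\sqrt{\delta_i}$ on $E_i$. This is the Oseledets splitting of $\nu$, with exponents $\frac12\log\delta_i$.
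\end{prop}

\pf{Proof} The absolutely continuous part $\mu_a$ is nonzero and invariant. Put $L_i=(T_i)_a$. By (\ref{ac}) and Lemma \ref{mult}, $g=\sum L_i$ is positive definite $\mu_a$-almost everywhere, and $L_i$ has rank at most $m_i$. Since $\sum m_i=k$, the injection $T_xX\to\bigoplus T_xX/\ker L_i$ is bijective. So the spaces $E_i=\bigcap_{j\ne i}\ker L_j$ form an orthogonal splitting, and $g=L_i$ on $E_i$. The relations $f^*L_i=\delta_iL_i$ give its invariance and the similarity ratios.

Almost every orbit returns infinitely often to a set on which $g$ and $\omega$ are uniformly comparable. Computing the exponents along these returns gives $\frac12\log\delta_i\neq0$. We take for $\nu$ an ergodic component of $\mu_a$. \fin

Theorem \ref{THL} will follow from three lemmas. The first one bounds entire curves.

\begin{lem}\label{disc}
For every compact $K\subset X\setminus\Sigma$ there are $\rho,C>0$ with the following property. If $\gamma:\C\to X$ is holomorphic, $\gamma(0)\in K$ and $\gamma^*T\le dd^c|t|^2$, then $|\gamma'(t)|\le C$ for $|t|\le \rho$. In particular, if $\gamma^*T=0$ and $\gamma(0)\notin\Sigma$, then $\gamma'(0)=0$.
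\end{lem}

For a $(1,1)$-current in variables $(w,y)$, we call \emph{$w$-block} the matrix of its coefficients on the $dw_a\wedge d\bar w_b$. The second lemma recovers a current from one block.

\begin{lem}\label{split}
Let $S$ be a closed positive $(1,1)$-current on $\C^m\times\C^n\ni(w,y)$ whose $w$-block is a constant Hermitian form $Q$. Then
$$S=dd^c\,Q\big(w+h(y)\big)+R,$$
where $h:\C^n\to\C^m$ is holomorphic, $h(0)=0$, and $R$ is pulled back from a closed positive current on $\C^n$. If $Q=0$, then $S$ itself is pulled back from $\C^n$.
\end{lem}

The third one is the renormalization step. We write $S^i_x=\xi_x^*T_i$, a current on $E^u_x$.

\begin{lem}\label{renorm}
Let $j\le\min(i,s)$. Suppose that, for almost every $x$, the current $S^i_x$ is pulled back from the variables $z_j,\dots,z_s$. Then, for almost every $x$, its $z_j$-block is constant, and it is zero if $j<i$.
\end{lem}

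\pf{Proof of Theorem \ref{THL}} It is enough to treat unstable manifolds. Fix $i$ and apply Lemmas \ref{renorm} and \ref{split} for $j=1,2,\dots$ in turn. Each step with $j<i$ removes the variable $z_j$. Hence $S^i_x=0$ if $i>s$. If $i\le s$, the step $j=i$ gives
\begin{equation}\label{form}
S^i_x=dd^c\,Q_i(Z_i)+R_i,\qquad Z_i=z_i+h_i(z_{i+1},\dots,z_s),
\end{equation}
where $R_i$ is pulled back from the variables $z_{i+1},\dots,z_s$. It has continuous potentials because $S^i_x$ does. The map $z\mapsto Z$ is a holomorphic automorphism of $E^u_x$ fixing $0$.

We may assume $x\notin\Sigma$. We show by induction on $i$ that $Q_i$ is positive definite and $R_i=0$. Suppose that $Q_i(v)=0$ with $v\ne0$. Consider the entire curve given by $Z_i=tv$ and $Z_l=0$ for $l\ne i$. The variables $z_{i+1},\dots,z_s$ vanish on it, so $S^l_x$ restricts to zero for $l\ge i$. The same holds for $l<i$ by the induction hypothesis. The image of this curve under $\xi_x$ is immersed at $x$ and contradicts Lemma \ref{disc}. So $Q_i$ is positive definite.

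Next, $(S^i_x)^{m_i+1}=0$ by Lemma \ref{mult}. Expanding (\ref{form}) gives $\big(dd^cQ_i(Z_i)\big)^{m_i}\wedge R_i=0$. Since $R_i$ involves only the slower variables, $R_i=0$.

In coordinates $Z_i$ which are orthonormal for the $Q_i$, the map $\xi_x$ is therefore flat. \fin

\pf{Proof of Lemma \ref{disc}} By (\ref{kahler}), the function $w=|t|^2+\psi\circ\gamma$ is subharmonic and $dd^cw\ge\epsilon_0\gamma^*\omega$. It is at most $1$ on the unit disc, and $w(0)\ge\min_K\psi$. Jensen's formula gives
$$\int_{|t|<2\rho}\gamma^*\omega\le \frac{C_K}{|\log 2\rho|}\qquad(2\rho<1).$$
There is $\hbar>0$, depending only on $X$, such that a holomorphic disc of radius $\rho$ and area less than $\hbar$ has derivative $O(1/\rho)$ at its centre \cite[Lemma 4.3.1]{MS}. Choose $\rho$ so that the bound above is less than $\hbar$. For the last assertion, apply the first to $\gamma(Nt)$ and let $N\to\infty$. \fin

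\pf{Proof of Lemma \ref{split}} Write $S=dd^cu$ and suppose first that $u$ is smooth. For $v\in\C^n$, the function $\partial_v\bar\partial_vu$ is nonnegative. It is pluriharmonic in $w$, because $Q$ is constant. Hence it does not depend on $w$. The mixed coefficients $u_{y_c\bar w_a}$ are antiholomorphic in $w$, again because $Q$ is constant. By positivity
$$|u_{y_c\bar w_a}|^2\le u_{w_a\bar w_a}\,u_{y_c\bar y_c},$$
so they are bounded in $w$, and therefore independent of $w$. Convolution preserves the hypotheses, so in general the coefficients of $S$ do not depend on $w$.

Choose coordinates with $Q=\sum_{a\le m'}|w_a|^2$, and set $b_a=\sum_cu_{y_c\bar w_a}dy_c$. Positivity gives $b_a=0$ for $a>m'$. The current $b_a$ on $\C^n$ is $\partial$-closed. It is also $\bar\partial$-closed, because the $y$-block does not depend on $w$. Thus $b_a=dh_a$ with $h_a$ entire and $h_a(0)=0$.

The difference $R=S-dd^cQ(w+h)$ is closed, has only a $y$-block, and does not depend on $w$. It is positive, as one sees by evaluating $S$ on the vector fields $(-dh(v),v)$. \fin

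\pf{Proof of Lemma \ref{renorm}} Let $M_x$ be the $z_j$-block of $S^i_x$. Having chosen a Lebesgue measure $\lambda$ on $E^u_x$, we view $M_x$ as a measure with values in the Hermitian forms on $E_j(x)$. We norm these forms using $g_x$. Identifying $\mathcal P_n(x)$ with its preimage under $\xi_x$, put
$$e_n(x)=\inf_Q\frac{|M_x-Q\lambda|\big(\mathcal P_n(x)\big)}{\lambda\big(\mathcal P_n(x)\big)} .$$
Here $Q$ runs over all Hermitian forms if $j=i$, and $Q=0$ if $j<i$. The ratio does not depend on the choice of $\lambda$.

A triangular map has constant Jacobian. On currents pulled back from $z_j,\dots,z_s$, it acts on the $z_j$-block through the constant linear map $A_j$. We use this observation twice.

First, apply it to $P_x$. We have $P_x^*S^i_{f(x)}=\delta_iS^i_x$, and $A_j$ is a similarity of ratio $\sqrt{\delta_j}$. Hence
\begin{equation}\label{scale}
e_0(f^nx)=(\delta_i/\delta_j)^n\,e_n(x).
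\end{equation}

Second, apply it to the changes of base point. It shows that, for almost all points $x$ of an atom of $\mathcal P$, the measures $M_x$ are one and the same measure up to constant linear maps. The $\mathcal P_n$ cut this atom into nested countable partitions with diameters tending to $0$. By the martingale differentiation theorem, almost every point of the atom is a Lebesgue point of this measure along these partitions. So for almost every $x$, the sequence $e_n(x)$ tends to $0$ if $j=i$, and is bounded if $j<i$.

In both cases (\ref{scale}) gives $e_0(f^nx)\to0$. Since $\nu$ is invariant, $e_0=0$ almost everywhere. By (\ref{scale}) again, $e_{-n}(x)=0$ for all $n\geq0$, and the sets $\mathcal P_{-n}(x)$ exhaust the leaf. \fin

\section{Regular systems}

We call the system \emph{regular} if the conclusion of Theorem \ref{THR} holds. Theorem \ref{TH} is contained in the next proposition and its proof.

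\begin{prop}\label{equiv}
For a hyperbolically polarized system, the following are equivalent:
\begin{itemize}
\item[1)] $\mu$ is not singular;
\item[2)] the system is regular;
\item[3)] the system is a Kummer example;
\item[4)] $\mu$ is absolutely continuous.
\end{itemize}
\end{prop}

The implication $1)\Rightarrow2)$ is Theorem \ref{THR}, and $4)\Rightarrow1)$ is clear. We prove Theorem \ref{THR} first. It rests on the following form of Journ\'e's lemma \cite{Jo}, proved in the appendix. The graphs in the statement need not be disjoint, nor depend continuously on the point.

\begin{lem}\label{journe}
For every $n\ge1$ there is $\epsilon>0$ with the following property. Let $u$ be a bounded function on an open subset of $\R^a\times\R^b$ containing $0$. Suppose that through every point $(x,y)$ near $0$ pass two graphs contained in this open set: the graph of a map $\sigma$ defined on $B(x,\rho_0)\subset\R^a$, and the graph of a map $\tau$ defined on $B(y,\rho_0)\subset\R^b$. Suppose that $\sigma$ and $\tau$ are $\epsilon$-Lipschitz, and that
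$$\sigma,\qquad \tau,\qquad u(\cdot,\sigma(\cdot)),\qquad u(\tau(\cdot),\cdot)$$
have $\mathcal C^{n+1}$ norm at most $M$, where $\rho_0$ and $M$ do not depend on the point. Then $u$ is of class $\mathcal C^n$ near $0$.
\end{lem}

Let $\nu$ be as in Section 3. Apply Lemma \ref{disc} to the restrictions of a flat map to the lines through $0$. It shows that the flat maps $\varphi:\C^p\to X$ with $\varphi(0)$ in a compact subset of $X\setminus\Sigma$ send a fixed ball $B_\rho$ into small coordinate balls, with uniform bounds on all derivatives. Their limits on $B_\rho$ are flat, since the potentials are continuous. The next lemma controls their tangent planes.

\begin{lem}\label{tangent}
For $\nu$-almost every $x_0$ there is $c>0$ with the following property. If $\varphi_n:\C^p\to X$ are flat and $\varphi_n(0)\to x_0$, then every cluster value $\ell$ of $d_0\varphi_n$ has image $E^u_{x_0}$ and satisfies $|\ell v|\ge c|v|$.
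\end{lem}

The same statements hold for flat maps on $\C^q$ and the stable space.

\pf{Proof of Theorem \ref{THR}} Let $\Lambda=\mathrm{Supp}\,\nu$, and fix a typical point $x_0\in\Lambda\setminus\Sigma$. Choose holomorphic coordinates at $x_0$ whose axes are tangent to $E^u_{x_0}$ and $E^s_{x_0}$, and potentials $u_i$ of the $T_i$ in this chart. Let $\epsilon<1$ be given by Lemma \ref{journe} for $n=4$.

Every $y\in\Lambda$ near $x_0$ is a limit of typical points. By Theorem \ref{THL} and Lemma \ref{pesin}, their unstable manifolds are images of flat maps and lie in $\Lambda$. Passing to a limit, we get a flat map $\varphi:B_\rho\to\Lambda$ with $\varphi(0)=y$.

By Lemma \ref{tangent} and the bounds on derivatives, if $y$ is close enough to $x_0$, the image of $\varphi$ contains a horizontal graph through $y$ which is $\epsilon$-Lipschitz. The radius of this graph, and the derivatives of its parametrization by $\varphi^{-1}$, are controlled independently of $y$. Each $u_i\circ\varphi$ is the sum of a fixed quadratic form and a uniformly bounded pluriharmonic function. So the $u_i$ have uniformly bounded derivatives of order at most $5$ along these graphs. In the same way there is a vertical graph through $y$, contained in $\Lambda$, with the same properties.

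The set $\Lambda$ contains a neighbourhood of $x_0$. Indeed, let $w$ be near $x_0$ and let $y\in\Lambda$ be closest to $w$ in the chart. The vector $w-y$ is orthogonal to both graphs through $y$. Their tangent spaces span $\C^k$, so $w=y$.

Lemma \ref{journe} now shows that the $u_i$ are of class $\mathcal C^4$ near $x_0$. There the form $T$ coincides almost everywhere with $g$. So it is positive definite at some point, and hence on an open set. \fin

\pf{Proof of Lemma \ref{tangent}} Take $x_0\notin\Sigma$ recurrent and regular for Oseledets' theorem. We may also assume that the mass of $T$ on $B(x_0,t)$ is $O(t^{2k})$, since this holds Lebesgue almost everywhere. After extraction, $\varphi_n$ converges on $B_\rho$ to a flat map $\varphi$ with $d_0\varphi=\ell$.

Let $K\subset X\setminus\Sigma$ be a compact neighbourhood of $x_0$. For infinitely many $m\geq0$, the point $f^{-m}x_0$ is interior to $K$. For such $m$ and large $n$, the flat map $f^{-m}\circ\varphi_n\circ D^m$ sends $0$ into $K$. Lemma \ref{disc} gives $\|d_{x_0}f^{-m}\circ\ell\circ D^m\|\le C$ with $C$ independent of $m$. Thus the vectors in the image of $\ell$ are exponentially contracted along a sequence of negative iterates. They belong to $E^u_{x_0}$.

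For each small $t$, the current $T$ has a potential $u_t$ on $B(x_0,t)$ such that
\begin{equation}\label{pot}
u_t\le Ct^2,\qquad u_t(x_0)\ge-Ct^2 .
\end{equation}
To see this, rescale $B(x_0,4t)$ to $B(0,4)$ and divide $T$ by $t^2$. The resulting currents have bounded mass, so they have potentials bounded in $L^1(B(0,2))$. These potentials are bounded above on $B(0,1)$. By Jensen's formula and the assumption on the mass, their mean on the unit sphere exceeds their value at $0$ by a bounded amount. This proves (\ref{pot}).

Let $v$ be a unit vector. The closed disc of radius $\tau$ in the direction $v$ is sent by $\varphi$ into $B(x_0,t)$, with $t=2\tau|\ell v|+C'\tau^2$. Since $\varphi$ is flat, the mean of $u_t\circ\varphi$ on the boundary of this disc is $u_t(x_0)+\tau^2$. So $\tau^2\le2Ct^2$ by (\ref{pot}). Letting $\tau\to0$ gives $|\ell v|\ge(8C)^{-1/2}$. \fin

\pf{Proof of Proposition \ref{equiv}}

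\medskip\noindent
$2)\Rightarrow3)$. Let $\Omega$ be the largest open set on which the $T_i$ are of class $\mathcal C^2$ and $T>0$. It is invariant. On $\Omega$, the finite invariant measure $\mu$ has a positive continuous density. So Poincar\'e recurrence gives:
\begin{equation}\label{rec}
\text{if $h$ is continuous on $\Omega$ and $h\circ f=ch$ with $c>0$, $c\ne1$, then $h=0$.}
\end{equation}

\noindent\emph{Flat charts.} As in Proposition \ref{conf}, the forms $T_i$ define on $\Omega$ a splitting $\bigoplus E_i$, now of class $\mathcal C^2$. The distribution $\ker T_i=\bigoplus_{j\ne i}E_j$ is integrable, because $T_i$ is closed and of constant rank. We show that it is holomorphic, by an argument of the kind used by Ghys \cite{G} for Anosov maps.

For vector fields $v$ in $E_i^{1,0}$ and $w$ in $E_j^{1,0}$, with $j\ne i$, let $\kappa_{ij}(v,w)$ be the component of $[\bar v,w]$ in $E_i^{1,0}$. This is an $f$-invariant tensor. Its norm for the metric $T$ satisfies $|\kappa_{ij}|\circ f=\delta_j^{-1/2}|\kappa_{ij}|$, so it vanishes by (\ref{rec}). Together with integrability, this says that $\ker T_i$ is stable under $\bar\partial$.

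Hence $\ker T_i$ is locally the kernel of a holomorphic submersion to $\C^{m_i}$, and the closed form $T_i$ is the pull-back of a K\"ahler form. These submersions form a coordinate system in which $T$ is a product metric. The norm of the curvature of the $i$-th factor is a continuous function on $\Omega$, which is multiplied by $\delta_i^{-1}$ under $f$. It vanishes by (\ref{rec}).

So every $x\in\Omega$ has a flat chart $\Phi_x:(\C^k,0)\to(X,x)$. It is unique up to the group $U=\prod U(m_i)$. Let $\rho(x)>0$ be the supremum of the radii $\rho\le1$ for which $\Phi_x$ is defined and flat on $B^p_\rho\times B^q_\rho$. This function is locally bounded below. So for almost every $x\in\Omega$, the sequence $\rho(f^nx)$ tends to $0$ neither as $n\to+\infty$ nor as $n\to-\infty$.

\medskip\noindent\emph{Continuation to $\C^k$.} Fix $x\in\Omega$ and $\rho<\rho(x)$. We claim that $\Phi_x$ extends meromorphically to $\C^p\times B^q_\rho$, with $\Phi_x^*T_i=\omega_i$.

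Let $y=\Phi_x(z,w)$ with $(z,w)\in B^p_\rho\times B^q_\rho$. The chart $\Phi_x(\cdot+(z,w))$ at $y$ can be written $f^n\circ\Phi_{f^{-n}y}\circ D^{-n}$. For almost every $(z,w)$ it is therefore defined and flat on $D^n(B^p_c\times B^q_c)$, for some $c>0$ and infinitely many $n\geq 0$. Given $N>\rho$, we obtain in this way a flat extension of $\Phi_x$ to
$$\mathcal D=(B^p_\rho\times B^q_\rho)\cup(B^p_N\times O),$$
where $O\subset B^q_\rho$ is open and of full measure. The extension is single-valued, since the pieces are convex and their nonempty intersections meet $B^p_\rho\times B^q_\rho$.

By Hartogs' lemma on the radius of convergence in $z$, every holomorphic function on $\mathcal D$ extends to $B^p_N\times B^q_\rho$. A theorem of Ivashkovich \cite{I} states that a meromorphic map from a domain of $\C^k$ to a compact K\"ahler manifold extends to the envelope of holomorphy. So $\Phi_x$ extends meromorphically to $B^p_N\times B^q_\rho$.

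Let $v$ be a potential of $\Phi_x^*T_i-\omega_i$ on this convex set. The form $\partial v$ is holomorphic and closed on $\mathcal D$, so it extends. Hence $v$ agrees on the connected set $\mathcal D$ with a function pluriharmonic on $B^p_N\times B^q_\rho$. As $\mathcal D$ has full measure, $dd^cv=0$. The claim follows on letting $N\to\infty$.

Now choose $x$ with $\rho(f^nx)>c>0$ for infinitely many $n\geq0$. The relation $\Phi_x=f^{-n}\circ\Phi_{f^nx}\circ D^n$ extends $\Phi_x$ to $D^{-n}(\C^p\times B^q_c)$, and these sets exhaust $\C^k$. We have obtained a meromorphic map $\Phi:\C^k\dashrightarrow X$ with $\Phi^*T_i=\omega_i$ for all $i$.

\medskip\noindent\emph{The group.} Let $W\subset\C^k$ be the set where $\Phi$ is a local biholomorphism. Its complement is a proper analytic set. Let $\Gamma$ be the group of affine maps $\gamma$ with linear part in $U$ such that $\Phi\circ\gamma=\Phi$. It is discrete, because $\Phi$ is locally injective on $W$.

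If two points of $W$ have the same image, the local map $\Phi^{-1}\circ\Phi$ between them preserves each $\omega_i$. It is then affine, and belongs to $\Gamma$ by analytic continuation. So $W/\Gamma$ injects into $X$, and its volume for $(\sum\omega_i)^k$ is at most $\int_XT^k<\infty$.

A discrete group of Euclidean motions of finite covolume is crystallographic. By Bieberbach's theorem, its translations form a lattice $\Gamma_0$ of finite index. Put $A=\C^k/\Gamma_0$ and $G=\Gamma/\Gamma_0$. Then $\Phi$ induces a dominant meromorphic map $A\dashrightarrow X$ and a bimeromorphic map $A/G\dashrightarrow X$.

Near a generic point, $F=\Phi^{-1}\circ f\circ\Phi$ is defined and satisfies $F^*\omega_i=\delta_i\omega_i$. So $F$ is affine with linear part in $DU$, and $f\circ\Phi=\Phi\circ F$ everywhere. It follows that $F$ normalizes $\Gamma$, hence $\Gamma_0$, and descends to $A$.

It remains to see that the inverse map $X\dashrightarrow A/G$ is holomorphic. Let $a$ and $b$ be the projections to $A$ and $X$ of a resolution of the graph of $A\dashrightarrow X$. The currents $b^*T$ and $a^*\sum\omega_i$ have continuous potentials and agree outside a proper analytic set, so they are equal. The first vanishes on the fibres of $b$. Hence $a$ is constant on the components of these fibres. The graph of $X\dashrightarrow A/G$ is therefore finite and bimeromorphic over the manifold $X$, so it is the graph of a morphism.

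\medskip\noindent
$3)\Rightarrow4)$. Let $\Phi:A\dashrightarrow X$ be the generically finite map given by the Kummer structure, with $f\circ\Phi=\Phi\circ F$. Write $\Phi^*T_i=\theta_i+dd^cv_i$, where $\theta_i$ is a constant form and $v_i\in L^1(A)$ has mean zero. The affine map $F$ preserves Haar measure and the space of constant forms. So $F^*\Phi^*T_i=\delta_i\Phi^*T_i$ gives $v_i\circ F=\delta_iv_i$. Taking $L^1$ norms, we get $v_i=0$. Thus $\mu$ is smooth outside a proper analytic set, to which it gives no mass. \fin

\bigskip
\noindent{\bf APPENDIX}

\point We prove Lemma \ref{journe} by a compactness argument of Campanato type. Write $B(t)$ for the product of the balls of radius $t$ centred at $0$ in $\R^a$ and $\R^b$.

We first claim that there are $\theta\in(0,\frac12)$, $\epsilon>0$ and $C$ with the following property. Suppose that $|v|\le1$ on $B(1)$. Suppose that through each point of $B(3/4)$ pass a horizontal and a vertical $\epsilon$-Lipschitz graph over the unit balls, along which the derivatives of order $n+1$ of $v$ are at most $\epsilon$. Then there is a polynomial $P$ of degree at most $n$, with coefficients bounded by $C$, such that
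$$|v-P|\le\theta^{n+1/2}\quad\text{on }B(\theta).$$

Consider functions $v_j$ satisfying the hypotheses with $\epsilon_j\to0$. By interpolation, their first derivatives along the graphs are uniformly bounded. Given two points of $B(1/2)$, the horizontal graph through one meets the vertical graph through the other, at a distance from them controlled by their mutual distance. So the $v_j$ are uniformly Lipschitz on $B(1/2)$.

The graphs converge to coordinate planes. Any limit $v$ of the $v_j$ is therefore a polynomial of degree at most $n$ in each group of variables, hence a polynomial of degree at most $2n$. It is bounded by $1$ on $B(1/2)$. Its Taylor polynomial $P$ of order $n$ has bounded coefficients, and $|v-P|\le C_0\theta^{n+1}$ on $B(\theta)$, with $C_0$ depending only on $n,a,b$. Fix $\theta$ with $C_0\theta^{1/2}\le\frac12$. The claim follows by contradiction.

Now let $u$ be as in the lemma, and let $c$ be a point near $0$. Fix a small $\rho$, and put $\rho_j=\rho\theta^j$ and $K=1+\rho^{-n-1/2}\sup|u|$. Starting from $P_0=0$, we construct polynomials $P_j$ of degree at most $n$ such that
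$$|u-P_j|\le K\rho_j^{n+1/2}\quad\text{on }c+B(\rho_j).$$
To pass from $j$ to $j+1$, apply the claim to
$$v=K^{-1}\rho_j^{-n-1/2}\,(u-P_j)(c+\rho_j\,\cdot).$$
The coefficients of $P_{j+1}-P_j$ at $c$ are then $O(K\rho_j^{1/2})$, so those of $P_j$ remain $O(K)$. Consequently the derivatives of order $n+1$ of $v$ along the rescaled graphs are at most $C(M)\rho_j^{1/2}$. This is less than $\epsilon$ if $\rho$ is small, so the induction continues.

The $P_j$ converge to a polynomial $P_c$ with $|u-P_c|\le C|\cdot-c|^{n+1/2}$, uniformly in $c$. By Campanato's theorem \cite{Ca}, $u$ is of class $\mathcal C^{n,1/2}$ near $0$. \fin

\point We prove Corollary \ref{COR}. By (\ref{kahler}), the numbers $(f^{n*}[\omega])^l[\omega]^{k-l}$ and $(f^{n*}\beta)^l\beta^{k-l}$ are comparable, uniformly in $n$. By Lemma \ref{mult}, the dynamical degree $d_l$ is therefore the product of the $l$ largest numbers $\delta_i$, each counted $m_i$ times. The largest degree is $d_p$, and the currents
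$$T^+=\bigwedge_{i\le s}T_i^{m_i},\qquad T^-=\bigwedge_{i>s}T_i^{m_i}$$
satisfy $f^*T^\pm=d_p^{\pm1}T^\pm$.

When the action on cohomology is simple, these relations characterize the Green currents of $f$ and $f^{-1}$ among closed positive currents, up to a factor. Their normalized product is ergodic, hyperbolic, and is the unique measure of maximal entropy $\log d_p$ \cite{DS2}, \cite{DTD}. This measure is thus $\mu$. By Proposition \ref{equiv}, 1) and 4) are equivalent, and they imply that $\mu$ is absolutely continuous, hence 2).

Ledrappier and Young \cite{LY} attach to each Oseledets space a partial dimension, at most equal to its real dimension. The sum of the partial dimensions bounds the dimension of $\mu$. The entropy is the sum of the unstable partial dimensions weighted by the exponents, and likewise for $f^{-1}$. So 2) forces all partial dimensions to be maximal, which gives 3).

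Finally, 3) is Pesin's formula for both $f$ and $f^{-1}$. A hyperbolic measure satisfying both formulas is absolutely continuous \cite{L2}, \cite{LY}, and 1) follows. \fin

\point We justify the criterion given in the introduction. Suppose that the ratios $d_l/d_{l-1}$ take exactly two values $\delta_+>\delta_-$, respectively $p$ and $q$ times, and that $f^*$ is diagonalizable on $H^{1,1}(X,\C)$. Since $d_k=1$, we have $\delta_+>1>\delta_-$ and $d_p=\delta_+^p=\delta_-^{-q}$.

The spectral radii of $f^*$ and of its inverse on $H^{1,1}$ are $\delta_+$ and $\delta_-^{-1}$. So along a subsequence, $\delta_+^{-n}f^{n*}[\omega]$ and $\delta_-^{n}(f^{-n})^*[\omega]$ converge to nef classes $\alpha_+$ and $\alpha_-$. The number $(f^{m*}[\omega])^p[\omega]^q$ is comparable to the norm of $f^{m*}$ on $H^{p,p}$, which is at least $d_p^m$. Hence
$$\alpha_+^p\alpha_-^q=\lim d_p^{-2n}\,(f^{2n*}[\omega])^p[\omega]^q>0 .$$

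The class $\alpha_\pm$ lies in the sum of the eigenspaces of modulus $\delta_\pm$. On this space, $\delta_\pm^{-1}f^*$ generates a relatively compact group preserving nef classes. Let $\eta_\pm$ be the barycentre of the orbit of $\alpha_\pm$ under the closure of this group. It is a nef eigenvector with eigenvalue $\delta_\pm$, and lies in the relative interior of the convex hull of the orbit. So $C\eta_\pm-\alpha_\pm$ is nef for large $C$, and $(\eta_++\eta_-)^k>0$.

For automorphisms of positive entropy of surfaces and of hyperk\"ahler manifolds, the hypotheses hold by \cite{C} and \cite{O}.

\end{document}
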